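\documentclass[12pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Hp}{\mathbb H}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Stable corner formation \\ for the modified SQG patch equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Kiselev, Ryzhik, Yao, and Zlato\v s showed that two mirror-symmetric patches of opposite signs on the half-plane can become singular in finite time under the modified SQG evolution with a small parameter $\alpha>0$. We prove that a single smooth patch suffices, for every $\alpha\in(0,\frac12)$, on the half-plane as well as on any smooth bounded domain. We also identify a singularity which it develops: a corner on the boundary of the domain, with an angle that depends only on $\alpha$. The corner appears in every weak solution that obeys the maximum principle. No symmetry is needed, and the conclusion is stable under perturbations of the initial patch. The same theorem shows that the collision of two patches of opposite signs survives non-symmetric perturbations.
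\end{abstract}

\section{Introduction}

Proofs of singularity formation in inviscid fluid models usually rest on a symmetry, which holds the singular point in place and gives a sign to the velocity near it. They also often proceed by contradiction, and then say little about the singularity itself. One would like to know whether the singularity survives when the symmetry is broken, and what it looks like. We study these two questions for the modified surface quasi-geostrophic (SQG) equations in domains with boundaries.

\subsubsection*{The modified SQG equations and their patches}

Let $D$ be either the half-plane $\Hp:=\R\times\R^+$ or a bounded planar domain with a $C^\infty$ boundary. For $\alpha\in(0,\frac12)$ we consider
\begin{equation}\label{sqg}
\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=(-\partial_2\psi,\partial_1\psi),\qquad \psi=C_\alpha(-\Delta)^{-1+\alpha}\omega,
\end{equation}
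where $\Delta$ is the Dirichlet Laplacian on $D$. The constant $C_\alpha>0$ is chosen so that on $\Hp$,
\[
\psi(x)=\frac1{2\alpha}\int_\Hp\left(\frac1{|x-x'|^{2\alpha}}-\frac1{|x-\bar x'|^{2\alpha}}\right)\omega(x')\,dx',\qquad \bar x':=(x_1',-x_2').
\]
This gives the Biot-Savart law of \cite{KRYZ}. The endpoints $\alpha=0$ and $\alpha=\frac12$ of this family are the 2D Euler and SQG equations.

A $C^1$ patch solution is a weak solution of the form $\sum_k\theta_k\one_{\Omega_k(t)}$, where the finitely many bounded open sets $\Omega_k(t)\subseteq D$ have disjoint closures and their boundaries are simple closed $C^1$ curves. Regular Euler patches in the plane stay regular for all time, by the work of Chemin \cite{Ch} and of Bertozzi and Constantin \cite{BC}. For $\alpha>0$, the local theory in the plane goes back to Rodrigo \cite{R} and Gancedo \cite{G}, and numerical evidence of blow-up was given in \cite{CFMR}.

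\subsubsection*{Patches in domains with boundaries}

Kiselev, Yao, and Zlato\v s \cite{KYZ} proved that for $D=\Hp$ and $\alpha\in(0,\frac1{24})$, any patch data with $H^3$ boundaries, which may touch $\partial D$, launch a unique local $H^3$ patch solution. For the same $\alpha$, Kiselev, Ryzhik, Yao, and Zlato\v s \cite{KRYZ} found data for which this solution exists only for a finite time. They also showed that this never happens when $\alpha=0$.

Gancedo and Patel \cite{GP} extended well-posedness and blow-up to $H^2$ patches and $\alpha<\frac16$. Zlato\v s \cite{Z} refined the blow-up argument to cover $\alpha\le\frac14$, and applied it to smooth solutions too. Miao, Tan, Xue, and Xue \cite{MTXX} treated more general kernels. Jeon and Zlato\v s \cite{JZ} obtained well-posedness for touching $H^2$ patches in the plane when $\alpha\le\frac16$, and blow-up for a configuration of four patches. All these singular solutions change sign and are odd in $x_1$, and the proofs use oddness in an essential way.

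Corners have appeared in related problems. Jeon and Jeong \cite{JJ} studied patches in the plane that start with a corner. Bai, Xue, and Xue \cite{BXX} constructed traveling patches which meet $\partial\Hp$ at corners, and determined the angle. G\'omez-Serrano and Pasquariello \cite{GSP} found unbounded self-similar fronts which form a corner in the much more singular range $\alpha\in(\frac78,1)$, in our normalization.

\subsubsection*{The main results}

Our first result needs only one patch, and so only one sign.

\begin{theorem}\label{T.single}
Let $\alpha\in(0,\frac12)$ and let $D$ be the half-plane or a smooth bounded domain. There are a bounded simply connected $\Omega_0\subseteq D$ with a $C^\infty$ boundary and a time $T<\infty$ such that \eqref{sqg} has no $C^1$ patch solution on $[0,T]$ with $\omega(\cdot,0)=\one_{\Omega_0}$. In particular, if $D=\Hp$ and $\alpha<\frac1{24}$, then the unique local $H^3$ patch solution with these data becomes singular in finite time.
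\end{theorem}

This follows from a statement about all weak solutions (see Definition~\ref{D.weak}). Throughout the paper we write
\[
\beta:=1-2\alpha,\qquad k(y):=(1+y^2)^{-1-\alpha},\qquad F(a):=\int_a^\infty k(y)\,dy,\qquad k_0:=F(-\infty).
\]
We show in Lemma~\ref{L.angle} that for each $\mu\in[-1,0]$, the equation
\begin{equation}\label{angle}
N(\tau):=\tau\int_{-1}^1k(\tau y)\left(\frac2{1-y}\right)^{\beta}dy-F(-\tau)=\mu k_0
\end{equation}
has exactly one solution $\tau\in\R$. Let $\theta\in(0,\pi)$ satisfy $\cot\theta=\tau$, and define the wedge
\[
\omega^*(x):=\mu+\one_{\{x_1>\tau x_2\}}.
\]
For $\mu=0$, this is a single patch filling a sector of angle $\theta<\frac\pi2$. For $\mu=-\frac12$, we have $\theta=\frac\pi2$ and $\omega^*=\frac12\sgn x_1$. By the \emph{coordinates at} $q\in\partial D$ we mean the positively oriented Cartesian coordinates with origin $q$ whose second axis is the inner normal. We write $B_r$ for the disc of radius $r$ centered at the origin.

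\begin{theorem}\label{T.main}
Let $\alpha\in(0,\frac12)$, $\mu\in[-1,0]$, and let $D$ be as above. There are $\kappa,c,C>0$, depending only on $\alpha,\mu,D$, with the following property. Let $0<\ell\le r\le1$, and let $\omega$ be any weak solution to \eqref{sqg} on $[0,T]$ with values in $[\mu,\mu+1]$. Assume that in the coordinates at some $q_0\in\partial D$,
\begin{equation}\label{hyp}
\omega(\cdot,0)=\omega^*\qquad\text{a.e. on }\{x\in D\cap B_r:\ |x_1-\tau x_2|>\ell\}.
\end{equation}
Then there is a $C^1$ curve $q:[0,T]\to\partial D$ with $q(0)=q_0$ such that for every $t\le T$ with
\[
C\ell^{2\alpha}\le t\le c\,r^{2\alpha},
\]
the following hold in the coordinates at $q(t)$.

\smallskip\noindent
(a) For each $\gamma>0$ there is $\varrho>0$ such that $\omega(\cdot,t)=\omega^*$ a.e. on the set of all $x\in D\cap B_\varrho$ with $|x_1-\tau x_2|>\gamma|x|$.

\smallskip\noindent
(b) We have $\int_{D\cap B_\varrho}|\omega(x,t)-\omega^*(x)|\,dx=O(\varrho^{2+\kappa})$ as $\varrho\to0$.
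\end{theorem}

Thus a front which resembles the wedge at one scale turns into an exact corner of angle $\theta$ in finite time, and the corner then persists. Apart from the bounds on $\omega$, nothing is assumed outside $B_r$ or inside the strip $|x_1-\tau x_2|\le\ell$. In particular, \eqref{hyp} survives all small displacements of the part of the patch boundary that lies inside $D$, after a small increase of $\ell$. The data may also be smooth functions, in which case the theorem produces a jump discontinuity.

For $\mu=0$, the patch $\Omega_0$ in Theorem~\ref{T.single} is a triangle standing on $\partial D$ with rounded vertices. The angle $\theta$ is then the contact angle of the traveling patches in \cite{BXX}. For $\mu\in(-1,0)$, the theorem describes a collision of two patches with opposite signs and any ratio of strengths. The data of \cite{KRYZ}, divided by $2$, satisfy \eqref{hyp} with $\mu=-\frac12$. So that collision occurs for all $\alpha\in(0,\frac12)$, and it is stable under perturbations which are not odd.

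Let us also say what is not proved here. A regular solution breaks down no later than the corner appears, but we do not show that the corner is its first singularity. We prove no local well-posedness for regular patches: outside the settings of \cite{KYZ,GP,JZ}, our results should be read as statements about weak solutions, which exist for all time. Finally, the initial front must be close to the angle $\theta$ at some scale. We do not know whether every regular patch that touches $\partial D$ becomes singular.

The proof does not use the triangular barrier of \cite{KRYZ}. We measure the distance of $\omega$ from the translates of $\omega^*$, and show that it improves from each scale to the next. There are two main ingredients. The first is an inequality, \eqref{key} below, which holds for perturbations of any size. It controls the rounded tip of the patch, where the equation cannot be linearized. The second is a Liouville theorem for the equation linearized at $\omega^*$.

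Several of the tools have precedents. Distance-weighted errors are used in relative entropy methods for interfaces, as in Fischer and Hensel \cite{FH}. The symmetrization of first moments is in the spirit of Iftimie, Sideris, and Gamblin \cite{ISG}, and comparison with a foliation by translates recalls Alberti, Ambrosio, and Cabr\'e \cite{AAC}. The iteration follows De Giorgi's improvement of flatness, combined with a Liouville theorem as in Simon \cite{S}. The partial fraction structure of the linearized symbol is familiar from meromorphic L\'evy processes \cite{KKP}.

From now on $\alpha$, $\mu$, and $\tau$ are fixed. The constants $c,C>0$ may change from line to line.

\section{Weak solutions and the moving frame}\label{sec:frame}

In this section we define weak solutions and reduce \eqref{sqg} to a local problem on the half-plane.

\subsubsection*{The definition of weak solutions}

If $\omega\in L^1\cap L^\infty$, then $u\in C^\beta(\bar D)$ is divergence free and tangent to $\partial D$. See \cite[Lemma 4.1]{KRYZ} for $D=\Hp$, and the proof of Lemma~\ref{L.flat} below for bounded $D$.

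\begin{definition}\label{D.weak}
A weak solution to \eqref{sqg} on $[0,T]$ is a bounded map $\omega:[0,T]\to L^1(D)\cap L^\infty(D)$, weak-$*$ continuous in $L^\infty(D)$, such that for all $\zeta\in C^1_c(\bar D)$,
\begin{equation}\label{weak}
\frac d{dt}\int\omega\zeta\,dx=\int\omega\,u\cdot\nabla\zeta\,dx.
\end{equation}
\end{definition}

The velocity of a weak solution is continuous in $(x,t)$. By approximation, we may also use Lipschitz test functions that depend on time. The patch solutions of \cite{KRYZ,KYZ} are weak solutions, see \cite[Section 2]{KRYZ}. Any integrable data with values in $[\mu,\mu+1]$ launch a global weak solution with values in this interval. Indeed, one replaces $\psi$ by $e^{\epsilon\Delta}\psi$, solves the regularized problem, and lets $\epsilon\to0$ using the uniform H\"older bound on $u$.

\subsubsection*{Straightening the boundary}

If $D=\Hp$, let $\Xi(x):=q_0+x$. Otherwise let $\mathbf z$ be the arclength parametrization of the component of $\partial D$ through $\mathbf z(0)=q_0$, with $D$ on its left, inner normal $\nu$, and curvature $\varkappa$. For small $x_2\ge0$ let
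\[
\Xi(x):=\mathbf z(x_1)+n\,\nu(x_1),\qquad\text{where}\quad n-\tfrac12\varkappa(x_1)n^2=x_2
\]
and $n$ is the small root. This map preserves area and orientation. In the coordinates at $\Xi(a,0)$ we have $\Xi(x+ae_1)=x+O(|x|^2)$.

\begin{lemma}\label{L.flat}
There are $r_0,C>0$, depending only on $\alpha$ and $D$, such that the following holds for $|\omega|\le1$ and $a\in\R$. Let $\Xi_a:=\Xi(\cdot+ae_1)$. There is $\omega^\flat\in L^1(\Hp)$ with $|\omega^\flat|\le1$ and $\omega^\flat=\omega\circ\Xi_a$ on $\Hp\cap B_{r_0}$, whose half-plane stream function $\psi^\flat$ satisfies
\[
|\nabla(\psi\circ\Xi_a-\psi^\flat)(x)-\nabla(\psi\circ\Xi_a-\psi^\flat)(0)|\le C|x|^{1-\alpha}\qquad\text{on }\Hp\cap B_{r_0}.
\]
\end{lemma}

\begin{proof}
Only bounded $D$ need a proof. On both $D$ and $\Hp$ we have, with the same constant $C_\alpha'$,
\[
\psi=C_\alpha'\int_0^\infty U_h\,h^{-1-2\alpha}\,dh,\qquad U_h:=(h^{-2}-\Delta)^{-1}\omega.
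\]
Let $p:=2/\alpha$ and $h\le1$. The maximum principle gives $|U_h|\le h^2$. By the interior and boundary $W^{2,p}$ estimates \cite[Chapter 9]{GT}, the $L^p$ averages of $\nabla^iU_h$ over discs of radius $h$ (intersected with $D$) are at most $Ch^{2-i}$ for $i=0,1,2$. Morrey's inequality then gives $|\nabla U_h|\le Ch$ and $[\nabla U_h]_{C^{1-\alpha}}\le Ch^\alpha$. For $h\ge1$, the $U_h$ are bounded in $W^{2,p}(D)$. Integrating in $h$ yields $u\in C^\beta(\bar D)$.

Take $r_0$ small and a smooth cutoff $\chi_0$ equal to $1$ on $B_{r_0}$ and supported in $B_{2r_0}$. Let $\omega^\flat:=\chi_0\,\omega\circ\Xi_a$ and
\[
W_h:=\chi_0\,U_h\circ\Xi_a-(h^{-2}-\Delta_\Hp)^{-1}\omega^\flat.
\]
In the coordinates $\Xi_a$, the second order coefficients of the Laplacian differ from the flat ones by $O(x_2)$. So for $h\le1$, the $L^p$ average of $(h^{-2}-\Delta)W_h$ over the disc of radius $h$ centered at $x$ is at most $C(x_2+h)$. The Green function of $h^{-2}-\Delta_\Hp$ has a logarithmic singularity and decays exponentially on the scale $h$. Hence $|W_h(x)|\le Ch^2(x_2+h)$. Another application of the $W^{2,p}$ estimates gives
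\[
|\nabla W_h(x)-\nabla W_h(0)|\le
\begin{cases}
Ch|x| & \text{if } h\le|x|,\\
Ch^{1+\alpha}|x|^{1-\alpha} & \text{if } |x|\le h\le1.
\end{cases}
\]
For $h\ge1$ the same difference is at most $C|x|^{1-\alpha}$ on $\Hp\cap B_{r_0}$, since $W_h$ is bounded in $W^{2,p}$ there. Integration against $h^{-1-2\alpha}dh$ finishes the proof.
\end{proof}

\subsubsection*{The moving frame}

We will follow a fluid particle on $\partial D$, and apply a shear which makes the edge of the wedge vertical. After the shear, the half-plane kernel becomes
\[
\Gamma(x,x'):=\frac1{2\alpha}\left[\big(m^2+(x_2-x_2')^2\big)^{-\alpha}-\big(m^2+(x_2+x_2')^2\big)^{-\alpha}\right],
\]
where $m:=x_1-x_1'+\tau(x_2-x_2')$. It is symmetric, positive in $\Hp\times\Hp$, invariant under horizontal translations, and zero when $x_2x_2'=0$. Also, $|\nabla^i\Gamma|\le C|x-x'|^{-i-2\alpha}$ for $i=0,1,2$. An important role will be played by the positive symmetric kernel
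\begin{equation}\label{K}
K(x,x'):=(\partial_{x_2}+\partial_{x_2'})\Gamma(x,x')=\frac{2(x_2+x_2')}{\big(m^2+(x_2+x_2')^2\big)^{1+\alpha}}.
\end{equation}
Note that $\nabla_x\Gamma(0,x')=(0,K(0,x'))$. So the velocity generated by $h\in L^\infty(\Hp)$, relative to its value at the origin, is the field $V[h]$ with components
\[
V_1[h](x):=-\int_\Hp\big(\partial_{x_2}\Gamma(x,x')-K(0,x')\big)h(x')\,dx',\qquad
V_2[h](x):=\int_\Hp\partial_{x_1}\Gamma(x,x')h(x')\,dx'.
\]
These integrals converge absolutely, and $[V[h]]_{C^\beta}\le C\|h\|_{L^\infty}$. For $p\in\R$ and $L>0$ we have
\begin{equation}\label{Vsym}
V[h(\cdot-pe_1)]=V[h](\cdot-pe_1)-V[h](-pe_1),\qquad V[h(L\,\cdot)]=L^{-\beta}V[h](L\,\cdot).
\end{equation}
If $h_j$ are uniformly bounded and $h_j\to0$ in $L^1_{\rm loc}(\bar\Hp)$, then $V[h_j]\to0$ locally uniformly.

Let $Q_L:=(-L,L)\times[0,L)$, $H_p:=\one_{\{x_1>p\}}$, and $H:=H_0$. We say that $f$ is \emph{transported by $v$ in $Q_L$} if $v$ is continuous, divergence free, and tangent to $\partial\Hp$, the function $f$ is weak-$*$ continuous in time, and \eqref{weak} holds with $(f,v)$ in place of $(\omega,u)$ for all $\zeta\in C^1_c(Q_L)$.

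\begin{definition}\label{D.front}
A front on $[0,T]$ with constant $C_0$ is a pair $(f,v)$ such that $f:\Hp\times[0,T]\to[0,1]$ equals $H$ outside $Q_4$, it is transported by $v$ in $Q_4$, and
\begin{equation}\label{err}
|v-V[f+\mu]|\le C_0|x|^{1-\alpha}\qquad\text{on }Q_4\times[0,T].
\end{equation}
\end{definition}

Let $\omega$ be a weak solution with values in $[\mu,\mu+1]$. By Peano's theorem, there is a trajectory $q(t)=\Xi(a(t),0)$ of $u$ on $\partial D$ with $a(0)=0$. For $R>0$ define
\begin{equation}\label{frame}
f(x,t):=\omega\Big(\Xi\big(a(R^{2\alpha}t)+R(x_1+\tau x_2),\,Rx_2\big),\,R^{2\alpha}t\Big)-\mu\qquad\text{for }x\in Q_4,
\end{equation}
and $f:=H$ outside $Q_4$. Let $v$ be the velocity in these variables.

\begin{lemma}\label{L.front}
There are $R_0,C_0>0$, depending only on $\alpha,\mu,D$, such that $(f,v)$ is a front with constant $C_0$ whenever $R\le R_0$.
\end{lemma}

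\begin{proof}
Up to the dilation, the change of variables preserves area and orientation. Hence $v$ is the skew gradient of the transformed stream function minus its value at the origin, and it transports $f$ in $Q_4$. Let $h$ be the function $\omega^\flat$ from Lemma~\ref{L.flat}, dilated and sheared in the same way. That lemma gives $|v-V[h]|\le CR^\alpha|x|^{1-\alpha}$ on $Q_4$. The function $h-f-\mu$ is bounded and vanishes on $Q_4$. So $V[h-f-\mu]$ is Lipschitz on $Q_2$, bounded on $Q_4$, and zero at the origin. This yields \eqref{err}.
\end{proof}

\section{The steady wedge and its linearization}\label{sec:wedge}

In the rest of the paper, $w:\R\to[0,1]$ is a fixed smooth non-increasing function with $w=1$ on $(-\infty,1]$ and $w=0$ on $[2,\infty)$. Integrals in the height variables $y,y'$ are over $(0,\infty)$ unless indicated otherwise.

\subsection{The velocity field of the wedge}

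\begin{lemma}\label{L.angle}
For each $\mu\in[-1,0]$, equation \eqref{angle} has exactly one solution $\tau\in\R$, and $N'(\tau)>0$. This solution is $0$ for $\mu=-\frac12$ and positive for $\mu=0$.
\end{lemma}

\begin{proof}
We have $N(-\tau)=-k_0-N(\tau)$, and so $N(0)=-\frac12k_0$. It therefore suffices to find $\tau_\alpha>0$ such that $N(\tau_\alpha)=0$, $N>0$ on $(\tau_\alpha,\infty)$, and $N'>0$ on $[0,\tau_\alpha]$.

Let $b(y):=(\frac2{1-y})^\beta-1$, which is positive on $(-1,1)$. Then $N(\tau)=\tau\int_{-1}^1k(\tau y)b(y)\,dy-F(\tau)$, and for $\tau>0$,
\[
\frac{N(\tau)}{\tau k(\tau)}=\int_{-1}^1\left(\frac{1+\tau^2}{1+\tau^2y^2}\right)^{1+\alpha}b(y)\,dy-\int_1^\infty\left(\frac{1+\tau^2}{1+\tau^2y^2}\right)^{1+\alpha}dy.
\]
The right-hand side has a positive derivative, is negative for small $\tau$, and tends to $\infty$ as $\tau\to\infty$. Let $\tau_\alpha$ be its unique zero, and let $\tau\in[0,\tau_\alpha]$.

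If $(1+2\alpha)\tau^2\ge1$, then $(\tau k(\tau))'\le0$ and $N(\tau)\le0$, so the product rule gives $N'(\tau)>0$. Otherwise $(yk(y))'>0$ for $|y|\le\tau$, and differentiating the above formula for $N$ gives $N'(\tau)\ge k(\tau)>0$.
\end{proof}

Let $S(a,a')$ be the set of all $x'\in\Hp$ such that $x_1'$ lies between $a$ and $a'$.

\begin{lemma}\label{L.vstar}
The field $v^*:=V[H+\mu]$ is continuous, homogeneous of degree $\beta$, and satisfies
\begin{equation}\label{vstar}
v_1^*(x)=-\sgn(x_1)\int_{S(0,x_1)}K(x,x')\,dx',\qquad v_2^*(x)=\int\Gamma(x,(0,y))\,dy.
\end{equation}
In particular, $x_1v_1^*(x)<0$ when $x_1\neq0$, and $v_2^*(x)>0$ when $x_2>0$.
\end{lemma}

\begin{proof}
The formula for $v_2^*$ follows from $\partial_{x_1}\Gamma=-\partial_{x_1'}\Gamma$. If $h$ depends only on $x_1'$, then $\int\partial_{x_2'}\Gamma\,dx_2'=0$ and \eqref{K} give
\[
V_1[h](x)=-\int_\Hp\big(K(x,x')-K(0,x')\big)h(x_1')\,dx'.
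\]
Since $K$ is invariant under horizontal translations, $v_1^*(x)-v_1^*(0,x_2)$ equals the expression in \eqref{vstar}. It remains to show that $v_1^*(0,1)=0$.

Integrate first in $x_1'$, and use $\int((1+y)^{-2\alpha}-y^{-2\alpha})\,dy=-1/\beta$. This gives $V_1[1](0,1)=2k_0/\beta$ and
\[
V_1[H](0,1)=-2\int(1+y)^{-2\alpha}\left[F\Big(\tau\frac{y-1}{y+1}\Big)-F(\tau)\right]dy+\frac2\beta F(\tau).
\]
Integrating by parts and then taking $\frac{y-1}{y+1}$ as the new variable, we obtain
\begin{equation}\label{VH}
V_1[H](0,1)=-\frac2\beta N(\tau).
\end{equation}
So $v_1^*(0,1)=\frac2\beta(\mu k_0-N(\tau))=0$.
\end{proof}

\subsection{The linearized operator}

Let $g(y,y'):=\Gamma((0,y),(0,y'))$. This kernel is symmetric and homogeneous of degree $-2\alpha$. With $g_0:=\int g(1,y)\,dy$, we have $v_2^*(0,y)=g_0y^\beta$. Define
\[
\cA h(y):=g_0y^\beta h(y)-\int g(y,y')h(y')\,dy'.
\]
We will see that a small horizontal displacement $\delta(y,t)$ of the edge of the wedge solves $\partial_t\delta+\partial_y\cA\delta=0$, up to a function of $t$. Formally $\cA y^z=A(z)y^{z+\beta}$, where
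\[
A(z):=g_0-\int g(1,y)y^z\,dy\qquad\text{for }-2<\re z<2\alpha.
\]

For $y\in(0,1)$ we have
\begin{equation}\label{gseries}
g(1,y)=\frac{(1+\tau^2)^{-\alpha}}{2\alpha}\left[(1-y)^{-2\alpha}-|1-ye^{2i\theta}|^{-2\alpha}\right]=\sum_{n\ge1}c_ny^n,
\end{equation}
with $c_1=2k(\tau)$. All $c_n$ are non-negative. To see this, write $(1-y)^{-\alpha}=\sum_{j\ge0}b_jy^j$ with $b_j>0$. Then the coefficient of $y^n$ in the bracket is $\sum_{j+l=n}b_jb_l(1-\cos2(j-l)\theta)$.

For $y>1$, symmetry and homogeneity give $g(1,y)=\sum_nc_ny^{-n-2\alpha}$. Let
\[
R_n(z):=(n-\beta-z)(n+1+z),\qquad d_n:=\frac{c_n(2n+2\alpha)}{R_n(0)}\ge0.
\]
Integrating term by term, we find $\int g(1,y)y^z\,dy=\sum_nd_nR_n(0)/R_n(z)$. Hence $\sum_nd_n=g_0$ and
\[
A(z)=-z(z+1+\beta)\sum_{n\ge1}\frac{d_n}{R_n(z)}.
\]
This continues $A$ meromorphically. The zero at $z=0$ comes from translations of the wedge, and the pole at $z=2\alpha$ from the speed of its tip. We remove both by setting
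\begin{equation}\label{P}
P(z):=R_1(z)\sum_{n\ge1}\frac{d_n}{R_n(z)},\qquad\text{so that}\qquad \frac{z-2\alpha}{z+1+\beta}A(z)=\frac z{z+2}P(z).
\end{equation}

\begin{lemma}\label{L.symbol}
There are $\sigma\in(1,1+\alpha)$ and $c>0$ such that $P$ is analytic and bounded on the strip $-\frac12\le\re z\le\sigma$, and on this strip
\[
\re P(z)\ge c,\qquad\text{and}\qquad \re[(z+\beta)P(z)]\ge c\,(\re z+\beta)\quad\text{when }\re z\ge-\beta.
\]
\end{lemma}

\begin{proof}
The difference $R_n-R_1$ is a positive constant for $n\ge2$, so
\[
P(z)=g_0-\sum_{n\ge2}\frac{d_n'}{R_n(z)}\qquad\text{with }d_n'\ge0.
\]
Let $z=a+i\xi$ with $a\in[-\frac12,1+2\alpha)$, and let $n\ge2$. Then $|R_n(z)|\ge R_n(a)>0$, and $R_n(a)$ decreases in $a$. Hence $P(a)$ is non-increasing and $|g_0-P(z)|\le g_0-P(a)$. In particular, $\re P(z)\ge P(a)$.

Next let $a':=a+\beta\ge0$, $z':=z+\beta$, and $n':=n+2\alpha$. Then
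\[
(n+n')\frac{z'}{R_n(z)}=\frac n{n-z'}-\frac{n'}{n'+z'}.
\]
The real part of the right-hand side, minus its value at $\xi=0$, equals
\[
-\xi^2\left[\frac n{n-a'}\cdot\frac1{(n-a')^2+\xi^2}-\frac{n'}{n'+a'}\cdot\frac1{(n'+a')^2+\xi^2}\right]\le0.
\]
Therefore $\re[(z+\beta)P(z)]\ge(a+\beta)P(a)$.

By continuity of $P$, it remains to prove $P(1)>0$. By \eqref{P}, this is equivalent to $A(1)>0$. Identity \eqref{VH} holds for all values of $\tau$, and with homogeneity it gives
\[
\int_{\Hp}\big(\Gamma((0,1),x')-K(0,x')\big)H(x')\,dx'=-\int_0^1V_1[H](0,y)\,dy=\frac{2N(\tau)}{\beta(1+\beta)}.
\]
We differentiate this in $\tau$. The two kernels on the left depend on $(x_1',\tau)$ only through $x_1'+\tau(x_2'-1)$ and $x_1'+\tau x_2'$, respectively. So
\[
\frac{2N'(\tau)}{\beta(1+\beta)}=\int\big[(1-y)g(1,y)+c_1y^{-2\alpha}\big]dy=g_0-\int\big[g(1,y)-c_1y^{-1-2\alpha}\big]y\,dy.
\]
The last expression is $A(1)$, because the continuation of $A$ to $2\alpha<\re z<1+2\alpha$ is obtained by subtracting $c_1y^{-1-2\alpha}$ from $g(1,y)$. Lemma~\ref{L.angle} now yields $A(1)>0$.
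\end{proof}

\subsection{A Liouville theorem}

We fix $s\in(1,\sigma)$ for the rest of the paper. Note that $s<1+\alpha$. If $\zeta\in C^\infty_c([0,\infty))$ and $\int\zeta\,dy=0$, then $\int y\zeta'\,dy=0$, and \eqref{gseries} shows that $\cA\zeta'(y)=O(y^{-2-2\alpha})$ as $y\to\infty$. So the right-hand side of \eqref{lin} below converges.

\begin{proposition}\label{P.liouville}
Let $\delta:(-\infty,0]\to L^2_{\rm loc}([0,\infty))$ be weakly continuous and satisfy
\begin{equation}\label{growth}
\int_0^L\delta(y,t)^2\,dy\le CL^{2s+1}\qquad\text{for all }L\ge1\text{ and }t\le0.
\end{equation}
Assume that for all $\zeta\in C^\infty_c([0,\infty))$ with $\int\zeta\,dy=0$,
\begin{equation}\label{lin}
\frac d{dt}\int\zeta\delta\,dy=\int\delta\,\cA\zeta'\,dy.
\end{equation}
Then $\delta(\cdot,t)$ is constant for each $t\le0$.
\end{proposition}

\begin{proof}
Let $X_a:=L^2((0,\infty),y^{-2a-1}dy)$. The Mellin transform $\hat h(z):=\int h(y)y^{-z-1}dy$ is a multiple of an isometry from $X_a$ onto $L^2(\{\re z=a\})$. A bounded analytic function on a closed strip defines a bounded multiplier on $X_a$ for each line $\re z=a$ in the strip, and these operators agree on intersections of the spaces. Let $\cP$ be the multiplier with symbol $P$. By Lemma~\ref{L.symbol}, both $\cP$ and $\cP^{-1}$ are bounded on $X_a$ for $a\in[-\frac12,\sigma]$. We also define
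\[
\cM h(y):=h(y)-\frac2{y^2}\int_0^yy'h(y')\,dy'.
\]
This operator has symbol $\frac z{z+2}$, and its kernel consists of the constants.

We will prove that
\begin{equation}\label{linreg}
\int_0^1|\cM\delta(y,t)|^2y^{-2\sigma-1}\,dy\le C\qquad\text{for a.e. }t\in(-\tfrac12,0),
\end{equation}
with a constant controlled by the one in \eqref{growth}. This suffices. Indeed, $L^{-s}\delta(Ly,L^{2\alpha}t)$ satisfies the same hypotheses for each $L\ge1$. So \eqref{linreg} gives
\[
\int_0^L|\cM\delta(y,t)|^2y^{-2\sigma-1}\,dy\le CL^{2(s-\sigma)}\qquad\text{for a.e. }t\in(-\tfrac12L^{2\alpha},0),
\]
and letting $L\to\infty$ yields $\cM\delta=0$.

\smallskip
\emph{Step 1: localization.} Since $\int\cA\zeta'\,dy=0$, we may subtract a bounded function of $t$ from $\delta$ and assume that $\int w\delta\,dy=0$. Let $\bar\delta:=w\delta$. Given any $\zeta\in C^\infty_c([0,\infty))$, use in \eqref{lin} the test function $w(\zeta-\bar\zeta)$, where $\bar\zeta:=\int w\zeta\,dy/\int w\,dy$. Its derivative has zero first moment. So we may replace $g(y,y')$ by $g(y,y')-c_1y\,y'^{-1-2\alpha}\one_{\{y'>3\}}$, where $y$ is the variable of the test function and $y'$ that of $\delta$. After this replacement, the contributions of $w\zeta$ and $w\bar\zeta$ converge separately. An integration by parts gives
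\begin{equation}\label{loc}
\frac d{dt}\int\zeta\bar\delta\,dy=\int\bar\delta\,\cA\zeta'\,dy+\int\zeta h\,dy,
\end{equation}
where, with a bounded function $h_0(t)$ that comes from $\bar\zeta$,
\[
h=g_0y^\beta w'\delta+h_0(t)w+\int\Big[\big(w(y)-w(y')\big)\partial_yg(y,y')-c_1w(y)y'^{-1-2\alpha}\one_{\{y'>3\}}\Big]\delta(y')\,dy'.
\]
We estimate the bracket using \eqref{gseries}.
\begin{itemize}
\item For $y\le\frac12$, it vanishes when $y'\le1$. Otherwise it is the sum of a bounded compactly supported function of $y'$ and of $O(y\,y'^{-2-2\alpha})$.
\item For $\frac12\le y\le4$, it is $O(|y-y'|^{-2\alpha})$ when $y'\le8$, and $O(y'^{-2-2\alpha})$ when $y'\ge8$.
\item For $y\ge4$, it is $O(y^{-2-2\alpha})$ and vanishes when $y'\ge2$.
\end{itemize}
By \eqref{growth}, it follows that $h$ is a bounded function of $t$ plus $O(y)$ on $(0,\frac12)$, is bounded in $L^2(\frac12,4)$, and is $O(y^{-2-2\alpha})$ on $(4,\infty)$. Hence
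\begin{equation}\label{force}
\sup_{t\le0}\|\cM h(\cdot,t)\|_{X_b}\le C_b\qquad\text{for each }b\in[-\tfrac12,1).
\end{equation}

Equation \eqref{loc} says that $\partial_t\int_0^y\bar\delta+\cA\bar\delta=\int_0^yh$. We apply to it the operator $\cM_1Y:=Y-\frac2y\int_0^yY$, whose symbol is $\frac{z-1}{z+1}$. We have $\cM_1\int_0^y=\int_0^y\cM$, and \eqref{P} gives $\cM_1\cA=y^\beta\cP\cM$ on $X_{-1/2}$. So $\rho:=\cM\bar\delta$ is bounded in $X_{-1/2}$, equals $\cM\delta$ on $(0,1)$, and solves
\begin{equation}\label{rho}
\partial_t\int_0^y\rho+y^\beta\cP\rho=\int_0^y\cM h.
\end{equation}

\smallskip
\emph{Step 2: gain of decay at $y=0$.} Assume that $\|\rho\|_{L^2((t_0,0);X_b)}\le C$ for some $b\in[-\frac12,1)$ and $t_0<0$. This holds for $b=-\frac12$ and $t_0=-1$. Let $t_1\in(t_0,0)$, and let $\vartheta(t)$ be a smooth cutoff which vanishes for $t\le t_0$ and equals $1$ for $t\ge t_1$. Let $\tilde\rho$ and $G$ be mollifications in time, over the past, of $\vartheta\rho$ and $\vartheta\cM h+\vartheta'\rho$. These are smooth in $t$ with values in $X_{-1/2}\cap X_b$. By \eqref{force}, the norm of $G$ in $L^2_tX_b$ is bounded independently of the mollifier.

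Let $\tilde\pi:=\cP\tilde\rho$ and $a:=b+2\alpha$. By \eqref{rho}, we have $y^\beta\tilde\pi=\int_0^y(G-\partial_t\tilde\rho)$. Hardy's inequality then shows that $\tilde\pi$ is smooth in $t$ with values in $X_a$, and
\begin{equation}\label{rhomol}
\partial_t\tilde\rho+\partial_y(y^\beta\tilde\pi)=G\qquad\text{in }X_b.
\end{equation}
On the line $\re z=b$, the Mellin transform of the second term is $(z+1)\hat{\tilde\pi}(z+2\alpha)$.

If $a\le\sigma$, then $\tilde\rho=\cP^{-1}\tilde\pi$ also takes values in $X_a$. Multiplying \eqref{rhomol} by $y^{-a-b-1}\tilde\rho$ and integrating, we get
\[
\frac12\frac d{dt}\|\tilde\rho\|_{X_{b+\alpha}}^2+\frac1{2\pi}\int_{\re z=a}\re[(z+\beta)P(z)]\,|\hat{\tilde\rho}(z)|^2\,|dz|\le\|G\|_{X_b}\|\tilde\rho\|_{X_a}.
\]
We have $a+\beta=b+1\ge\frac12$. So Lemma~\ref{L.symbol} and removal of the mollifier yield $\|\rho\|_{L^2((t_1,0);X_a)}\le C$. By H\"older's inequality, the same holds for all exponents between $-\frac12$ and $a$. After finitely many such steps,
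\[
\|\rho\|_{L^2((-3/4,0);X_b)}\le C\qquad\text{for all }b\in[-\tfrac12,\sigma].
\]

\smallskip
\emph{Step 3: a bound at each time.} Now take $b:=\sigma-\alpha\in(0,1)$, $t_0:=-\frac34$, and $t_1:=-\frac12$ in \eqref{rhomol}, so that $a=\sigma+\alpha$. This time we first apply $\cP$, which is bounded on $X_b$, and then multiply by $y^{-2\sigma-1}\tilde\pi$. We obtain
\[
\frac12\frac d{dt}\|\tilde\pi\|_{X_\sigma}^2+\frac1{2\pi}\int_{\re z=b}\re[(z+1)P(z)]\,|\hat{\tilde\pi}(z+2\alpha)|^2\,|dz|\le C\|G\|_{X_b}\|\tilde\pi\|_{X_a}.
\]
By Lemma~\ref{L.symbol}, $\re[(z+1)P(z)]=\re[(z+\beta)P(z)]+2\alpha\re P(z)\ge c$ on this line. Therefore $\sup_t\|\tilde\pi\|_{X_\sigma}\le C$. Since $\cP^{-1}$ is bounded on $X_\sigma$, this proves \eqref{linreg}.
\end{proof}

\section{Finite time blow-up for $\alpha\in(0,\frac12)$}\label{sec:sing}

We will deduce Theorems~\ref{T.single} and \ref{T.main} from the following result about fronts.

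\begin{theorem}\label{T.front}
For each $C_0$ there are $T_*,\ell_*>0$ such that the following holds. If $(f,v)$ is a front on $[0,T_*]$ with constant $C_0$, and $f(\cdot,0)=H$ on $\{|x_1|>\ell_*\}$, then
\[
\int_{Q_L}|f(x,T_*)-H(x)|\,dx\le CL^{1+s}\qquad\text{for all }L\le1.
\]
Moreover, for each $\gamma>0$ we have $f(\cdot,T_*)=H$ on $\{|x_1|>\gamma|x|\}$ near the origin.
\end{theorem}

Here and below, equalities of bounded functions hold almost everywhere.

\subsection{Some estimates on fronts}

For $f:\Hp\to[0,1]$, let
\[
E_L(f,p):=\int_{Q_L}|f-H_p|\,|x_1-p|\,dx,\qquad Z_L:=\{x\in\Hp:\ \tfrac L2<|x_1|<2L\text{ and }x_2<L\}.
\]
We call $L$ dyadic if $L=2^n$ for some $n\in\mathbb Z$.

\begin{definition}
The function $f$ is flat at scale $L$ if $E_L(f,p)\le L^{2s+1}$ for some $|p|\le\frac L2$ and, in the case $L\le1$, also $f=H$ on $Z_L$.
\end{definition}

Every $f$ is flat at all scales $L>1$, because $E_L(f,0)\le L^3$.

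\begin{lemma}\label{L.E}
For $|p|,|p'|\le L$ we have the following:

\smallskip\noindent
(a) $L|p-p'|^2\le9\,(E_L(f,p)+E_L(f,p'))$.

\smallskip\noindent
(b) $E_L(f,p')\le2E_L(f,p)+4L|p-p'|^2$.

\smallskip\noindent
(c) $\int_0^L\big(\int_{-L}^L|f-H_p|\,dx_1\big)^2dx_2\le4E_L(f,p)$.
\end{lemma}

\begin{proof}
For (a), note that $|f-H_p|+|f-H_{p'}|=1$ on $S(p,p')$, and integrate over the middle third of this strip. For (b), consider separately the regions $|x_1-p|\ge|p-p'|$, where $H_p=H_{p'}$, and $|x_1-p|<|p-p'|$. Part (c) holds because a function on $\R$ with values in $[0,1]$ and integral $M$ has first absolute moment at least $M^2/4$ about any point.
\end{proof}

The next lemma shows that the flow carries the pure values $0$ and $1$ along $\partial\Hp$ toward the tip.

\begin{lemma}\label{L.barrier}
For each $\lambda\in(0,\frac12]$ there are $T_\lambda,\eps_\lambda>0$ such that the following holds. Let $f$ take values in $[0,1]$ and be transported by $v$ in $Q_4$ for $t\in[-T,0]$. Assume that for these times, $|v-v^*|\le\eps_\lambda$ on $Q_4$ and $f=H$ on $Z_2$. If either $T\ge T_\lambda$ or $f(\cdot,-T)=H$ on $\{|x_1|>\lambda\}$, then
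\[
f(\cdot,0)=H\qquad\text{on }\{\lambda<|x_1|<2\text{ and }x_2<1\}.
\]
\end{lemma}

\begin{proof}
We treat $x_1>0$. The other side is the same, with $f$ in place of $1-f$. By Lemma~\ref{L.vstar}, for some $c>0$ and small $\eps_\lambda$ we have $v_1\le-c$ on $[\lambda,3]\times[0,2]$ and $v_2\ge0$ on $[\lambda,3]\times[1,2]$.

In the first case we may take $T=T_\lambda:=1/c$, and we let $b(t)$ be linear with $b(-T)=1$ and $b(0)=\lambda$. In the second case we let $b\equiv\lambda$. Consider
\[
\zeta(x,t):=(x_1-b(t))_+\,w(x_2)\,w(x_1-1).
\]
We have $\partial_t\zeta+v\cdot\nabla\zeta\le0$ outside $Z_2$, while $1-f=0$ on the right half of $Z_2$. So $\int(1-f)\zeta\,dx$ is non-increasing. It is non-negative and vanishes at $t=-T$, so it also vanishes at $t=0$.
\end{proof}

The main step in the proof of Theorem~\ref{T.front} is that flatness passes to smaller scales.

\begin{proposition}\label{P.step}
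For each $C_0$ there are $T_0<\infty$ and $L_0\in(0,1)$ such that the following holds. Let $(f,v)$ be a front on $[0,t_0]$ with constant $C_0$, and let $L\le L_0$ be dyadic. Assume that $f(\cdot,t)$ is flat at all dyadic scales $\ge2L$ for each $t\in[0,t_0]$ with $t\ge t_0-T_0L^{2\alpha}$. Assume also that either $t_0\ge T_0L^{2\alpha}$ or $f(\cdot,0)=H$ on $\{|x_1|>L^2\}$. Then $f(\cdot,t_0)$ is flat at scale $L$.
\end{proposition}

We postpone its proof to Section~\ref{sec:step}.

\subsection{The finite time singularity analysis}

\begin{proof}[Proof of Theorem~\ref{T.front}]
By \eqref{err}, $|v|\le C_1$ on $Q_4$, with $C_1$ depending only on $\alpha,\mu,C_0$. Let $T_*:=L_0^s/(4C_1)$ and take $\ell_*\le\min\{C_1T_*,L_0^2\}$. Testing the equations for $f$ and $1-f$ with the functions $(\varrho-C_1t-|x-x^0|)_+$ shows that
\[
f(\cdot,t)=H\qquad\text{on }Q_3\cap\{|x_1|>\ell_*+C_1t\}
\]
for $t\le T_*$. Since $\ell_*+C_1t\le\frac12L_0^s$, it follows that $f(\cdot,t)$ is flat at all scales $L\ge L_0$, with $p=0$.

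For dyadic $L$, let $t_L:=0$ if $L^2\ge\ell_*$, and $t_L:=t_{2L}+T_0L^{2\alpha}$ otherwise. Then $\sup_Lt_L\le CT_0\ell_*^\alpha$, and we decrease $\ell_*$ so that this is at most $\frac12T_*$. Proposition~\ref{P.step} and induction show that $f(\cdot,t)$ is flat at scale $L$ for all $t\in[t_L,T_*]$. So for $t\in[\frac12T_*,T_*]$, it is flat at every dyadic scale.

Fix such a $t$, and let $p_L$ be the corresponding translations. Lemma~\ref{L.E}(a) gives $|p_L-p_{2L}|\le CL^s$. Since $p_L\to0$ as $L\to0$, we get $|p_L|\le CL^s$. Parts (b) and (c) of the lemma now yield
\begin{equation}\label{L1}
\int_{Q_L}|f(x,t)-H(x)|\,dx\le CL^{1+s},
\end{equation}
which proves the first claim.

For the second claim, fix $\lambda\in(0,\frac12]$. By \eqref{L1}, \eqref{err}, and \eqref{Vsym}, the fields $L^{-\beta}v(Lx,T_*+L^{2\alpha}t)$ converge to $v^*$ uniformly on $Q_4\times[-T_\lambda,0]$ as $L\to0$. So Lemma~\ref{L.barrier} applies for all small dyadic $L$, and gives $f(\cdot,T_*)=H$ on $\{\lambda L<|x_1|<2L,\ x_2<L\}$. Taking $\lambda\le\frac\gamma2$, these sets cover $\{|x_1|>\gamma|x|\}$ near the origin.
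\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.main}]
Let $C_0$ and $q$ be as in Section~\ref{sec:frame}. Given $t$, let $R:=(t/T_*)^{1/2\alpha}$ and define $f$ by \eqref{frame}. If the constant $c$ in the theorem is small enough, then $R\le R_0$, and at time $0$ the image of $Q_4$ lies in $B_r$. Since $\Xi(x)=x+O(|x|^2)$, hypothesis \eqref{hyp} gives $f(\cdot,0)=H$ on $\{|x_1|>\ell/R+C'R\}$, with $C'$ depending only on $\tau$ and $D$. We have $\ell/R+C'R\le\ell_*$ once $C$ is large enough and $c$ small enough.

Theorem~\ref{T.front} now applies. Returning to the coordinates at $q(t)$ introduces only displacements of order $|x|^2$. So we obtain (a), and also (b) with $\kappa:=s-1\in(0,1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.single}]
Let $\mu=0$, take a small $r$, and let $\ell$ be given by $C\ell^{2\alpha}=\frac12cr^{2\alpha}=:T$. The ratio $\ell/r$ does not depend on $r$. Consider a triangle in $\Hp$ of diameter $O(r)$, with base on $\partial\Hp$, which agrees with $\{x_1>\tau x_2\}\cap\Hp$ in $B_{2r}$. Round off its vertices on a scale much smaller than $\ell$ so that its boundary becomes $C^\infty$, and let $\Omega_0$ be the image of the result under $\Xi$. For small $r$, the function $\one_{\Omega_0}$ satisfies \eqref{hyp}.

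Suppose that $\one_{\Omega(t)}$ is a $C^1$ patch solution on $[0,T]$ with these data. By Theorem~\ref{T.main}, the Lebesgue density of $\Omega(T)$ at $q(T)$ is $\frac\theta{2\pi}\in(0,\frac14)$. This is impossible, because a $C^1$ domain has density $0$, $\frac12$, or $1$ at every point. The last claim follows since $H^3$ patch solutions are $C^1$ patch solutions.
\end{proof}

\subsection{Proof of Proposition~\ref{P.step}}\label{sec:step}

Assume that the proposition is false. Then for each integer $j\ge2$ there is a counterexample with $T_0=j$ and $L=L_j\le1/j$. We replace it by
\[
f(Lx,t_0+L^{2\alpha}t)\qquad\text{and}\qquad L^{-\beta}v(Lx,t_0+L^{2\alpha}t),
\]
and keep the names $f,v$. We consider these for $t\in[-T_j,0]$, where $T_j:=\min\{j,t_0L^{-2\alpha}\}$. We mostly drop the index $j$, and $o(\cdot)$ refers to $j\to\infty$, uniformly in $t$ unless stated otherwise.

Let $\eps:=L^{s-1}\to0$. For each $t\in[-T_j,0]$ and each dyadic $\Lambda\ge2$, there is $|p_\Lambda|\le\frac\Lambda2$ such that
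\begin{equation}\label{hyp2}
E_\Lambda(f,p_\Lambda)\le\eps^2\Lambda^{2s+1},\qquad\text{and we also have}\qquad f=H\text{ on }Z_2.
\end{equation}
The function $f$ is transported by $v$ in $Q_{4/L}$. Since $s-1<\alpha$, estimate \eqref{err} gives $v-V[f+\mu]=O(L^\alpha)=o(\eps)$ on bounded sets. After passing to a subsequence, one of the following holds:
\begin{itemize}
\item[(I)] $T_j\to\infty$.
\item[(II)] $T_j\to T_\infty<\infty$, and $f(\cdot,-T_j)=H$ on $\{|x_1|>L\}$. Note that $L=o(\eps)$.
\end{itemize}
We will reach a contradiction by showing that for large $j$,
\begin{equation}\label{goal}
f(\cdot,0)=H\text{ on }Z_1\qquad\text{and}\qquad E_1(f(\cdot,0),p)\le\eps^2\text{ for some }|p|\le\tfrac12.
\end{equation}

\subsubsection*{Step 1: the position of the front}

Let $\chi=\chi(x_1)$ be a smooth cutoff equal to $1$ on $[-\frac32,\frac32]$ and supported in $[-2,2]$. From now on $w=w(x_2)$ in integrals over $\Hp$. Define
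\[
p(t):=-\Big(\int w\,dy\Big)^{-1}\int_\Hp w\chi\,(f-H)\,dx,\qquad \eta:=f-H_{p(t)}.
\]
By \eqref{hyp2} and Lemma~\ref{L.E}(c), we have $|p-p_2|\le C\eps$. So $|p|\le\frac54$ for large $j$, and
\begin{equation}\label{orth}
\int_\Hp w\chi\eta\,dx=0,\qquad \eta=0\text{ on }\{\tfrac32\le|x_1|<4\text{ and }x_2<2\}.
\end{equation}
Lemma~\ref{L.E}(a) gives $|p_\Lambda-p_{2\Lambda}|\le C\eps\Lambda^s$, and hence $|p-p_\Lambda|\le C\eps\Lambda^s$. By parts (b) and (c), for all $\Lambda\ge1$,
\begin{equation}\label{eta}
\int_{Q_\Lambda}|\eta|\,|x_1-p|\,dx+\int_0^\Lambda\Big(\int_{-\Lambda}^\Lambda|\eta|\,dx_1\Big)^2dx_2\le C\eps^2\Lambda^{2s+1},\qquad\int_{Q_\Lambda}|\eta|\,dx\le C\eps\Lambda^{s+1}.
\end{equation}
In particular, $V[\eta]\to0$ locally uniformly. By \eqref{Vsym}, on bounded sets we have
\begin{equation}\label{vsplit}
v=v^*(\cdot-pe_1)-v^*(-pe_1)+V[\eta]+o(\eps),
\end{equation}
where the constant vector $v^*(-pe_1)$ is horizontal.

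The weak formulation, \eqref{eta}, and the divergence theorem on $\{x_1>p\}$ give
\[
p'\int w\,dy=-\int_\Hp f\,v\cdot\nabla(w\chi)\,dx=\int w(y)v_1(p,y)\,dy+o(1).
\]
Since $v_1^*(0,y)=0$, this means that $p'=-v_1^*(-pe_1)+o(1)$. So by Lemma~\ref{L.vstar},
\[
\sgn(p)\,p'\le-c|p|^\beta+o(1).
\]
Recall that $|p|\le\frac54$, and that $p(-T_j)=O(L)$ in case (II). In both cases it follows that $p\to0$ uniformly on bounded time intervals. Then \eqref{vsplit} shows that $v\to v^*$ uniformly on $Q_4$ for such times. Lemma~\ref{L.barrier} with $\lambda=\frac12$ now yields the first claim in \eqref{goal}. We also have $|p(0)|\le\frac12$ for large $j$.

\subsubsection*{Step 2: linearization}

Let
\[
\delta_j(y,t):=\frac1\eps\int_\R\chi(x_1)\eta(x_1,y,t)\,dx_1.
\]
By \eqref{eta} and \eqref{orth}, $\delta_j$ satisfies \eqref{growth} and $\int w\delta_j\,dy=0$. For fixed $\gamma>0$ and $\Lambda$, the integral of $|\eta|$ over $Q_\Lambda\cap\{|x_1-p|>\gamma\}$ is $O(\eps^2)$. This, the last bound in \eqref{eta}, and $s<1+2\alpha$ imply that
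\begin{equation}\label{conc}
\frac1\eps\int_\Hp\eta(x)\Phi(x-pe_1)\,dx=\int\delta_j(y)\Phi(0,y)\,dy+o(1)
\end{equation}
for each continuous $\Phi$ on $\bar\Hp$ with $|\Phi(x)|\le C(1+|x|)^{-2-2\alpha}$.

Let $\zeta\in C^\infty_c([0,\infty))$ satisfy $\int\zeta\,dy=0$. Then $\int\zeta(x_2)\chi H_p\,dx=0$, so testing with $\zeta(x_2)\chi(x_1)$ gives
\[
\eps\frac d{dt}\int\zeta\delta_j\,dy=\int_\Hp\eta\,v\cdot\nabla(\zeta\chi)\,dx-\int\zeta(y)v_1(p,y)\,dy.
\]
In the first integral, the term with $\chi'$ is $O(\eps^2)$. By \eqref{vsplit} and \eqref{conc}, the remaining term is $\eps\int\delta_j\,g_0y^\beta\zeta'\,dy+o(\eps)$.

In the second integral, $v_1^*(0,y)=0$ and constants do not contribute. After an integration by parts, \eqref{vsplit} gives
\[
\int\zeta(y)v_1(p,y)\,dy=\int_\Hp\eta(x)\Phi(x-pe_1)\,dx+o(\eps),\qquad\Phi(x):=\int\zeta'(y)\Gamma((0,y),x)\,dy.
\]
This $\Phi$ is continuous. It is $O(|x|^{-2-2\alpha})$ at infinity because $\int y\zeta'\,dy=0$ and $\Gamma((0,y),x)=yK(0,x)+O(|x|^{-2-2\alpha})$. So \eqref{conc} applies, and altogether
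\[
\frac d{dt}\int\zeta\delta_j\,dy=\int\delta_j\,\cA\zeta'\,dy+o(1).
\]

Extend $\delta_j$ to $t<-T_j$ by its value at $-T_j$. The last identity and $\int w\delta_j\,dy=0$ show that $\int\zeta\delta_j\,dy$ is uniformly Lipschitz in $t$ for every $\zeta\in C^\infty_c([0,\infty))$. So along a subsequence, $\delta_j(\cdot,t)$ converges weakly in $L^2_{\rm loc}([0,\infty))$ to some $\delta(\cdot,t)$ for every $t\le0$.

In case (II) we have $\delta_j(\cdot,-T_j)=O(L/\eps)\to0$, and so $\delta=0$ for $t\le-T_\infty$. Hence in both cases $\delta$ satisfies the hypotheses of Proposition~\ref{P.liouville} on all of $(-\infty,0]$. Since $\int w\delta\,dy=0$, we conclude that
\begin{equation}\label{weak0}
\delta_j(\cdot,t)\rightharpoonup0\quad\text{in }L^2_{\rm loc}([0,\infty))\qquad\text{for each }t\le0.
\end{equation}

\subsubsection*{Step 3: from weak to strong convergence}

Let $\varphi(x,t):=w(x_2)(x_1-p(t))$. Since $0\le f\le1$, we have $\eta\le0$ for $x_1>p$ and $\eta\ge0$ for $x_1<p$. By this and \eqref{orth},
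\[
J(t):=\int_{Q_3}w\,|\eta|\,|x_1-p|\,dx=-\int_\Hp\chi\varphi\,\eta\,dx.
\]
Use $\chi\varphi$ as a test function. The term containing $p'$ vanishes by \eqref{orth}. Also $\int H_p\,v\cdot\nabla(\chi\varphi)\,dx=0$, because $\varphi=0$ on $\{x_1=p\}$. Thus
\[
J'=-\int_{Q_3}\eta\,v\cdot\nabla\varphi\,dx.
\]
We insert \eqref{vsplit}. Constant horizontal vectors do not contribute, again by \eqref{orth}, and the error term contributes $o(\eps^2)$. So $J'=I_1+I_2+I_3+o(\eps^2)$, where $I_1,I_2,I_3$ are the contributions of $v^*(\cdot-pe_1)$, $V[\eta\one_{Q_3}]$, and $V[\eta\one_{\Hp\setminus Q_3}]$.

\smallskip
\emph{The term $I_1$.} We have $w'\le0$ and $v_2^*\ge0$, so \eqref{vstar} gives
\[
I_1\le-\int_{Q_3}w(x_2)|\eta(x)|\int_{S(p,x_1)}K(x,x')\,dx'\,dx.
\]
Let $Q':=Q_3\cap\{x_2<1\}$. We keep only the pairs with $x,x'\in Q'$ and those with $x_2'\in(1,2)$. On the latter we have $K\ge c$, and hence
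\begin{equation}\label{I1}
I_1\le-cJ-\mathcal D,\qquad\text{where}\quad\mathcal D:=\int_{Q'}|\eta(x)|\int_{S(p,x_1)\cap Q'}K(x,x')\,dx'\,dx.
\end{equation}

\smallskip
\emph{The term $I_2$.} The part of $V_1$ with $K(0,x')$ is a constant and drops out. Symmetrization in $x,x'$ gives $I_2=\int_{Q_3}\int_{Q_3}B(x,x')\eta(x)\eta(x')\,dx'\,dx$, where
\[
2B=w(x_2)K+\big(w(x_2')-w(x_2)\big)\partial_{x_2'}\Gamma-\big[(x_1-p)w'(x_2)-(x_1'-p)w'(x_2')\big]\partial_{x_1}\Gamma.
\]
On $Q'\times Q'$ we have $B=\frac12K$. This kernel is too singular at $\partial\Hp$ for \eqref{weak0} to be of use. Instead, we claim that
\begin{equation}\label{key}
\frac12\int_{Q'}\int_{Q'}K(x,x')\eta(x)\eta(x')\,dx'\,dx\le\mathcal D.
\end{equation}
Indeed, pairs on opposite sides of the line $\{x_1=p\}$ give a non-positive contribution, since $K>0$. For pairs on the same side, the symmetry of $K$ lets us drop the factor $\frac12$ and keep only those with $|x_1'-p|<|x_1-p|$. These satisfy $x'\in S(p,x_1)$, and $|\eta(x')|\le1$ gives \eqref{key}.

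On the rest of $Q_3\times Q_3$ we have $x_2+x_2'\ge1$. There $K$ is bounded and $|B|\le C|x_2-x_2'|^{-2\alpha}$. By \eqref{eta} and Young's inequality, the part of this set where $|x_2-x_2'|\le\gamma$ contributes at most $C\gamma^\beta\eps^2$. On the part where $|x_2-x_2'|>\gamma$, the kernel $B$ is bounded and Lipschitz in $(x_1,x_1')$. So by \eqref{eta}, that part contributes
\[
\eps^2\int_0^3\int_0^3B_\gamma(y,y')\delta_j(y)\delta_j(y')\,dy'\,dy+O_\gamma(\eps^3).
\]
Here $B_\gamma(y,y')$ equals $B((p,y),(p,y'))$ when $\max\{y,y'\}\ge1$ and $|y-y'|>\gamma$, and is zero otherwise. This kernel is bounded and independent of $p$ and $j$, so it defines a fixed compact operator on $L^2(0,3)$. By \eqref{weak0}, the double integral tends to $0$ for each $t$. Since $\gamma$ is arbitrary, we obtain $I_2\le\mathcal D+o(\eps^2)$ for each fixed $t$.

\smallskip
\emph{The term $I_3$.} By \eqref{orth}, only $x\in Q_2$ contribute. The last bound in \eqref{eta} and $|\nabla^2\Gamma|\le C|x-x'|^{-2-2\alpha}$ show that
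\[
\Theta:=\eps^{-1}\nabla\varphi\cdot V[\eta\one_{\Hp\setminus Q_3}]
\]
is bounded in $C^1(Q_2)$. Hence $I_3=-\eps^2\int_0^2\delta_j(y)\Theta(p,y)\,dy+O(\eps^3)$. The functions $\Theta(p,\cdot)$ lie in a compact subset of $L^2(0,2)$, so \eqref{weak0} gives $I_3=o(\eps^2)$ for each fixed $t$.

\smallskip
The terms $\mathcal D$ cancel when we add these estimates. We obtain
\[
J'\le-cJ+\eps^2e_j(t),
\]
where the functions $e_j\ge0$ are uniformly bounded and $e_j(t)\to0$ for each $t$. Moreover, $J\le C\eps^2$ by \eqref{eta}.

In case (I), Gronwall's inequality and dominated convergence give $\limsup_j\eps^{-2}J(0)\le Ce^{-cT}$ for every $T$. In case (II), we have $J(-T_j)=O(L^2)=o(\eps^2)$, and we apply them on $[-T_j,0]$. In both cases it follows that
\[
E_1(f(\cdot,0),p(0))\le J(0)=o(\eps^2).
\]
This proves the second claim in \eqref{goal}, and with it Proposition~\ref{P.step}. \qed

\end{document}
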